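\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\wt}{\widetilde}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Cotype and the Schur property of the dual}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B03, 46B07, 46B20}

\begin{abstract}
There is an infinite-dimensional Banach space of cotype~2 whose dual has the Schur property. Every space $E$ with separable dual is a quotient of a cotype~2 space with separable dual, and embeds into a space $Y$ such that $Y^*$ has the Schur property and $Y/E$ has cotype~2. In contrast, some separable space of nontrivial type embeds into no space whose dual has the Schur property.
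\end{abstract}

\maketitle

\section{INTRODUCTION}

The model of a Banach space whose dual has the Schur property is $c_0$. It is natural to ask how much of $c_0$ the other such spaces must retain, and which spaces they can contain. They are exactly the spaces that have the Dunford--Pettis property and do not contain $\ell_1$. Dilworth, Girardi and Johnson~\cite{DGJ} showed that, among separable spaces, they are also exactly those without a bounded fundamental total $wc_0^*$-biorthogonal system.

In 1980 Bourgain and Delbaen~\cite{BD} showed that an infinite-dimensional space with Schur dual need not contain $c_0$. Freeman, Odell and Schlumprecht~\cite{FOS} later embedded every space with separable dual into a space whose dual is isomorphic to $\ell_1$. These are all $\mathcal L_\infty$-spaces, so locally they still look like $c_0$. As far as we know, every earlier infinite-dimensional space with Schur dual contains $\ell_\infty^n$'s uniformly.

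Theorem~\ref{t:ex} shows that this local resemblance can also be removed. There is a space with Schur dual that has cotype~2, and its $n$-dimensional subspaces embed into $L_1$ with distortions that grow as slowly as one likes. Bounded distortion is impossible. The construction is general. Theorem~\ref{t:quo} writes every space with separable dual as the quotient of a cotype~2 space by a subspace with Schur dual. Theorem~\ref{t:emb} deduces that a space with separable dual and cotype $q$ embeds into a space with Schur dual that has cotype $r$ for all $r>q$.

A Schur dual need not be separable~\cite{H}, and the only evident restriction on a subspace of a space with Schur dual is that it not contain $\ell_1$. Theorem~\ref{t:no} shows that this condition is not sufficient, even for separable spaces that do not contain $\ell_1^n$'s uniformly.

The construction in Section~\ref{S:con} starts from that of Bourgain and Pisier~\cite{BP}, which rests on Kislyakov's extension method~\cite{Ki}. The Schur property holds for the same reason as in~\cite{BP}. The Bourgain--Pisier spaces do not embed into separable duals. We obtain a separable dual by extending only operators whose variation along a decomposition is controlled, and the main point, Proposition~\ref{p:ext}, is that enough extensions survive. Closely related in spirit are Pisier's theorem~\cite{P} that the dual of the James space has cotype~2 and the Gordon--Lewis property, and Ciesielski's~\cite{C} decomposition of H\"older functions by scales. Lipschitz-free spaces over snowflaked metrics were recently shown to have finite cotype~\cite{U}; those spaces contain~$\ell_1$. The use of a Tsirelson space to get slowly growing constants goes back to Johnson~\cite{J}.

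The example in Section~\ref{S:no} is a twisted sum, in the sense of Kalton and Peck~\cite{KP}, of a space of Pisier and Xu~\cite{PX} with $\ell_2$. Its analysis uses an exhaustion argument of the kind found in~\cite{GGMS}, together with random sampling as in~\cite{T}.

\section{NOTATION and TERMINOLOGY}

Banach spaces are real, subspaces are closed, and operators are bounded and linear. The closed unit ball of $X$ is $B(X)$, and $[n]=\{1,\dots,n\}$. A space has the \emph{Schur property} if its weakly null sequences are norm null; its weakly Cauchy sequences then converge in norm. We say that $X$ has \emph{Schur dual} if $X^*$ has the Schur property. This holds if and only if $X$ has the Dunford--Pettis property and does not contain $\ell_1$ (cf.~\cite[p.~23]{D}).

The space $X$ has \emph{cotype} $q$ if
\[
\Big(\sum\|x_i\|^q\Big)^{1/q}\leq C\,\E\Big\|\sum r_ix_i\Big\|
\]
for all finite sequences in $X$, where the $r_i$ are independent random signs. It has \emph{type} $p$ if $\E\|\sum r_ix_i\|\leq C(\sum\|x_i\|^p)^{1/p}$. It has the \emph{Gordon--Lewis property} if each $1$-summing operator $X\to Y$, viewed as a map into $Y^{**}$, factors through an $L_1$-space.

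Following~\cite{DGJ}, a biorthogonal system $\{x_n,x_n^*\}$ is a \emph{$wc_0^*$-system} if $\{x_n^*\}$ is semi-normalized and weakly null. It is \emph{$wc_0^*$-stable} if, in every space containing $X$ isomorphically, the $x_n^*$ have extensions with these two properties.

FDD stands for finite-dimensional decomposition. Given a basis or an FDD and an interval $J$ of $\N$, the coordinate projection onto $J$ is $P_J$. Other unexplained terms are as in~\cite{LT} and~\cite{DJT}.

\section{HOW FAR A SPACE WITH SCHUR DUAL CAN BE FROM $c_0$}

\begin{theorem}\label{t:ex}
Let $h\colon\N\to[1,\infty)$ tend to infinity. There is an infinite-dimensional Banach space $X$ with a shrinking basis such that
\begin{enumerate}
\item[\rm(a)] $X^*$ has the Schur property;
\item[\rm(b)] $X$ has cotype $2$ and the Gordon--Lewis property;
\item[\rm(c)] each $n$-dimensional subspace of $X$ is $Ch(n)$-isomorphic to a subspace of $L_1$, where $C$ is an absolute constant.
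\end{enumerate}
\end{theorem}

Condition (c) is best possible. If it held with $h$ bounded, then $X$ would embed into $L_1$. By~\cite{KaP}, $X$ would be reflexive or would contain $\ell_1$, and either alternative contradicts (a).

\begin{theorem}\label{t:quo}
Let $E^*$ be separable. There are a Banach space $X$ and an operator $Q$ from $X$ onto $E$ such that
\begin{enumerate}
\item[\rm(a)] $X^*$ is separable;
\item[\rm(b)] $X$ has cotype $2$ and the Gordon--Lewis property;
\item[\rm(c)] $\ker Q$ has Schur dual.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:emb}
Let $E^*$ be separable. Then $E$ embeds into a space $Y$ such that $Y^*$ is separable and has the Schur property, and $Y/E$ has cotype $2$. If $E$ has cotype $q$, then $Y$ has cotype $r$ for every $r>q$.
\end{theorem}

\begin{theorem}\label{t:no}
There is a separable Banach space $X$, of type $p$ for every $p<2$, that embeds into no space with Schur dual. Equivalently, every space with the Dunford--Pettis property that contains $X$ also contains $\ell_1$.
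\end{theorem}

By~\cite[Theorems 1 and 2]{DGJ}, a separable space has a bounded fundamental total $wc_0^*$-system exactly when it does not have Schur dual, and it has a bounded $wc_0^*$-stable system exactly when it contains $\ell_1$. Thus Theorems~\ref{t:ex} and~\ref{t:no} have the following consequence.

\begin{corollary}
Some infinite-dimensional space of cotype $2$ has no $wc_0^*$-system. Some separable space has no bounded $wc_0^*$-stable system, although every separable space containing it has a bounded fundamental total $wc_0^*$-system.
\end{corollary}

Theorems~\ref{t:ex} and~\ref{t:quo} are proved in Section~\ref{S:con}, and Theorem~\ref{t:no} in Section~\ref{S:no}. Here we derive Theorem~\ref{t:emb} from Theorem~\ref{t:quo}, using two standard three-space results.

\begin{fact}\label{f:3sp}
Let $E$ be a subspace of $Y$.
\begin{enumerate}
\item[\rm(a)] If $E$ and $Y/E$ have the Schur property, so does $Y$.
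\item[\rm(b)] If $E$ and $Y/E$ have cotype $q$, then $Y$ has cotype $r$ for all $r>q$. If they have type $p$, then $Y$ has type $r$ for all $r<p$.
\end{enumerate}
\end{fact}

\begin{proof}
In (a), a weakly null sequence in $Y$ is norm null modulo $E$. So it is a norm null perturbation of a weakly null sequence in $E$.

In (b), let $s$ be the infimum of the cotypes, respectively the supremum of the types, of $Y$. By the Maurey--Pisier theorem~\cite{MP}, an ultrapower of $Y$ contains $\ell_s$ ($c_0$ if $s=\infty$). Either the ultrapower of the quotient map is an isomorphism on a tail of this copy, or it sends some normalized block sequence to a null sequence. So $\ell_s$ embeds into the ultrapower of $Y/E$ or, after a small perturbation, into that of $E$. Hence $s\leq q$, respectively $s\geq p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:emb}]
By~\cite[Theorem A]{FOS} we may assume that $E\subset Y_0$, where $Y_0^*$ is isomorphic to $\ell_1$. Let $Q\colon X\to Y_0/E$ be given by Theorem~\ref{t:quo}, and put
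\[
Y=\{(y,x)\in Y_0\oplus X\colon\ y+E=Qx\}.
\]
The second coordinate maps $Y$ onto $X$ with kernel $E\oplus\{0\}$. The first maps $Y$ onto $Y_0$ with kernel $\{0\}\oplus\ker Q$. Hence $Y^*$ has a subspace isomorphic to $\ell_1$ with quotient isomorphic to the separable space $(\ker Q)^*$. Now apply Fact~\ref{f:3sp}.
\end{proof}

\section{CONSTRUCTING COTYPE 2 SPACES WITH SCHUR DUALS}\label{S:con}

Fix a space $Z$ with a normalized bimonotone shrinking basis. Let $V=Z^*$, let $\{v_k\}$ be the dual basis, and let $V_k$ be the span of $v_1,\dots,v_k$. We shall enlarge $V$ to a separable dual space $W$ whose predual has cotype~2.

\begin{definition}
A \emph{control} is a function on the intervals of $\N$ of the form
\[
d(J)=\sum_{i=1}^n\|P_Jf_i\|_V,
\]
where $f_1,\dots,f_n\in V$ are finitely supported. Its \emph{mass} is $d(\N)$. A vector $u$ in a space with an FDD, or an operator $u$ into such a space, is \emph{$a$-controlled} if there is a control $d$ of mass at most $a^2$ with
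\[
\|P_Ju\|^2\leq d(J)\qquad\text{for every interval }J.
\]
\end{definition}

\begin{remark}
Controls have the following properties.
\begin{enumerate}
\item[(C1)] A control is monotone, and $d(J\cup J')\leq d(J)+d(J')$ for adjacent intervals $J,J'$.
\item[(C2)] Sums and nonnegative multiples of controls are controls, so the $a$-controlled vectors form a convex set. For an interval $I$, the function $J\mapsto d(J\cap I)$ is a control of mass $d(I)$. The function $\delta_k(J)=1_J(k)$ is a control of mass one.
\item[(C3)] Let $J_1<J_2<\cdots$ be finite intervals and let $\varepsilon>0$. There is no sequence of controls $d_n$ with bounded masses such that $d_n(J_i)\geq\varepsilon$ for all $i\leq n$.
\end{enumerate}
To see (C3), write $d_n(J)=\int\|P_Jv\|\,d\nu_n(v)$, where $\nu_n$ is a positive measure of total mass $d_n(\N)$ on the weak$^*$ compact set $B(V)$. The integrand is weak$^*$ continuous when $J$ is finite. So a cluster point $\nu$ of $\{\nu_n\}$ would satisfy $\int\|P_{J_i}v\|\,d\nu\geq\varepsilon$ for all $i$. This contradicts dominated convergence.
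\end{remark}

Put $\Lambda=3600$ and $W_0=V_0=\{0\}$. Suppose that the finite-dimensional normed space $W_{k-1}=F_1\oplus\dots\oplus F_{k-1}$ has been defined. Choose $N_k\geq1$ and a linear map $j_k\colon W_{k-1}\to\ell_\infty^{N_k}$ with
\[
2\|w\|\leq\|j_kw\|_\infty\leq3\|w\|.
\]
As vector spaces, let $F_k=\mathbb Rv_k\oplus\ell_\infty^{N_k}$ and $W_k=W_{k-1}\oplus F_k$. Thus $V_k\subset W_k$. Set
\[
D_k=\big\{w+(y-j_kw)\colon\ w\in W_{k-1}\text{ is $\Lambda$-controlled},\ y\in B(\ell_\infty^{N_k})\big\}.
\]
The set $B(W_{k-1})\cup B(V_k)\cup D_k$ is bounded and symmetric, and it spans $W_k$. Let its closed convex hull be the unit ball of $W_k$.

\begin{lemma}\label{l:fun}
If $x\in B(W_{k-1}^*)$ and $z\in B(V_k^*)$ agree on $V_{k-1}$, then they have a common extension in $B(W_k^*)$ whose modulus is at most $1/2$ on $D_k$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem there is $\xi\in\ell_1^{N_k}$ with $\xi\circ j_k=x$ and $\|\xi\|_1\leq1/2$. Let the extension equal $\xi$ on $\ell_\infty^{N_k}$. Its value at $w+(y-j_kw)$ is $\xi(y)$.
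\end{proof}

By Lemma~\ref{l:fun}, the Hahn--Banach theorem and induction, both $W_{k-1}$ and $V_k$ sit isometrically in $W_k$. Let $W$ be the completion of $\bigcup W_k$. It contains $V$ isometrically, and $B(W)$ is the closed convex hull of $B(V)\cup\bigcup D_k$.

\begin{lemma}\label{l:bc}
Each $w\in\bigcup W_k$ is $2\Lambda\|w\|$-controlled. The sequence $\{F_k\}$ is a boundedly complete FDD of $W$.
\end{lemma}

\begin{proof}
A vector $v\in B(V_k)$ is $1$-controlled, since $\|P_Jv\|^2\leq\|P_Jv\|$. Let $e=w+(y-j_kw)\in D_k$, and let $d$ be a control for $w$ of mass at most $\Lambda^2$. If $k\notin J$, then $P_Je=P_Jw$. If $k\in J$, then $P_Je=e-P_{[1,\min J)}w$, which has norm at most $1+\Lambda$. So $d+(1+\Lambda)^2\delta_k$ is a control for $e$, of mass at most $3\Lambda^2$. A vector of norm less than one in $W_k$ lies in the convex hull of $B(V_k)\cup D_1\cup\dots\cup D_k$. The first assertion now follows from (C2).

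In particular $\|P_J\|\leq2\Lambda$, so $\{F_k\}$ is an FDD. Suppose that a series $\sum w_k$ with $w_k\in F_k$ has bounded partial sums and diverges. Then there are finite intervals $J_1<J_2<\cdots$ with $\inf_i\|\sum_{k\in J_i}w_k\|>0$. The controls of the partial sums contradict (C3).
\end{proof}

The next lemma is a form of~\cite[Theorem 1.6]{BP}.

\begin{lemma}\label{l:schur}
The quotient $W/V$ has the Schur property.
\end{lemma}

\begin{proof}
Otherwise there are $w_n\in\bigcup W_k$ whose images in $W/V$ are normalized and weakly null. Since $W_k$ is finite-dimensional,
\[
\liminf_n\operatorname{dist}(w_n,W_k+V)\geq1/2\qquad\text{for each }k.
\]
Let $x\in B(W_k^*)$ vanish on $V_k$. Repeated use of Lemma~\ref{l:fun} extends $x$ to $\wt x\in B(W^*)$ that vanishes on $V$ and has modulus at most $1/2$ on $D_l$ for all $l>k$. For any large $n$ there is $y\in B(W^*)$ that vanishes on $W_k+V$ and satisfies $y(w_n)\geq1/3$.

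Both functionals $\wt x\pm y/2$ extend $x$ and vanish on $V$. They have modulus at most one on every $D_l$, so they lie in $B(W^*)$. One of them has modulus at least $1/6$ at $w_n$. Restrict it to some $W_{k'}$ that contains $w_n$, with $k'>k$, and repeat. In the limit we get a functional on $W/V$ with modulus at least $1/6$ at infinitely many $w_n$, a contradiction.
\end{proof}

We turn to the extension of operators. In the next two statements $S$ is a subspace of an arbitrary Banach space $\wt S$, and $\Gamma=2+3\Lambda$.

\begin{lemma}\label{l:step}
\begin{enumerate}
\item[\rm(a)] Each operator $u\colon S\to F_k$ has an extension $\wt S\to F_k$ of norm at most $\Gamma\|u\|$.
\item[\rm(b)] Let $H\colon\wt S\to W_{k-1}$ be $\Lambda a$-controlled, with $\|H|_S\|\leq a/3$. Then there is $e\colon\wt S\to W_k$ such that $\|e\|\leq a$, $e=H$ on $S$, and $e-H$ maps into $F_k$.
\end{enumerate}
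\end{lemma}

\begin{proof}
(a) On $B(W_{k-1})\cup B(V_k)\cup D_k$, and hence on $B(W_k)$, the coefficient of $v_k$ is bounded by one and the $\ell_\infty^{N_k}$-component has sup norm at most $1+3\Lambda$. Extend these two components of $u$ by the Hahn--Banach theorem, and note that $\|tv_k+y\|\leq|t|+\|y\|_\infty$.

(b) Extend $j_kH|_S$ to $\sigma\colon\wt S\to\ell_\infty^{N_k}$ with $\|\sigma\|\leq a$, and let $e=H+(\sigma-j_kH)$. Then $e$ maps $B(\wt S)$ into $aD_k$.
\end{proof}

\begin{proposition}\label{p:ext}
Each $a$-controlled operator $u\colon S\to W_n$ has an extension $\wt S\to W_n$ of norm at most $10\Gamma a$.
\end{proposition}

\begin{proof}
The extension is built from left to right out of extensions on shorter intervals. Their sum tends to grow, and Lemma~\ref{l:step}(b) is used to bring its norm down. Doing this all at once would create a jump and spoil the control. So at each index only a suitable fraction of the sum is replaced.

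After dividing $u$ by $\Gamma$, we have a control $d$ with $\|P_Ju\|\leq\Gamma^{-1}d(J)^{1/2}$, and we need an extension of norm at most $10\,d(\N)^{1/2}$. By Lemma~\ref{l:step}(a), each $P_{\{k\}}u$ has an extension $u_k\colon\wt S\to F_k$ with $\|u_k\|\leq d(\{k\})^{1/2}$.

From now on $a$ is a positive parameter. For $s\geq0$ put
\[
\Phi_a(s)=16\sum_{i=0}^\infty\min\Big(\frac a{60^i},\ \frac{10800\cdot60^i\,s}{a}\Big).
\]
Splitting the sum where $a/60^i$ crosses $\sqrt{10800\,s}$ gives two geometric series. Therefore
\begin{equation}\label{e:phi}
\Phi_a(s)\leq32\cdot\tfrac{60}{59}\sqrt{10800\,s}\leq\Lambda\sqrt s .
\end{equation}
It is enough to prove the following for every $a>0$.

\medskip
\noindent$(*)_a$\quad\emph{If $I\subset[n]$ is an interval with $d(I)\leq a^2$, then $P_Iu$ has an extension $\theta_I\colon\wt S\to P_IW$ such that, for all intervals $J$,}
\[
\|P_J\theta_I\|\leq\min\big(10a,\ \Phi_a(d(J))\big).
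\]

If $a^2$ is smaller than every positive value of $d$ on the subintervals of $[n]$, then $P_Iu=0$ and $\theta_I=0$ works. So we may assume $(*)_b$ for $b=a/60$ and deduce $(*)_a$. Fix $I$ with $d(I)\leq a^2$, and put $r=b^2/3$. Note that
\begin{equation}\label{e:rec}
\Phi_a(s)=\Phi_b(s)+16a\min(1,s/r).
\end{equation}

\emph{Step 1: windows.} Going from left to right, split $I$ into successive shortest intervals on which $d>r$, called \emph{windows}, and a possibly empty remainder on which $d\leq r$. The windows and the remainder are the \emph{pieces} of $I$.

Define a measure $\gamma=\{\gamma_k\}$ on $I$ that gives mass one to each window and mass zero to the remainder, as follows. Let $[s,t]$ be a window, so that $d([s,t))\leq r$. If $d(\{t\})>r$, put $\gamma_t=1$. Otherwise $d([s,t])\leq2r$, and we put
\[
\gamma([s,k])=\frac{d([s,k])}{d([s,t])}\qquad(s\leq k\leq t).
\]
By (C1), in both cases $\gamma(J)\leq d(J)/r$ for intervals $J$ inside the window. An interval with $d(J)\leq r$ contains no window, so it meets at most two pieces. Hence
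\begin{equation}\label{e:gam}
\gamma(J)\leq2d(J)/r\qquad\text{if }J\subset I\text{ and }d(J)\leq r.
\end{equation}

\emph{Step 2: a first extension.} Form a random set $T$ by choosing one point from each window according to $\gamma$. Call the maximal intervals of $I\setminus T$ \emph{gaps}. The part of a window after its chosen point has $d\leq2r$. The part before it has $d\leq r$, as does the remainder. So each gap $G$ has $d(G)\leq3r=b^2$, and $(*)_b$ provides $\theta_G$. Put
\[
\chi=\E\Big(\sum_{G\text{ a gap}}\theta_G+\sum_{k\in T}u_k\Big),\qquad\chi_k=P_{\{k\}}\chi .
\]
Then $\chi$ extends $P_Iu$ and maps into $P_IW$. An interval $J\subset I$ meets at most $|T\cap J|+1$ gaps. Also $\E|T\cap J|=\gamma(J)$, $\|u_k\|\leq a$ and $10b=a/6$. Thus
\begin{equation}\label{e:chi}
\|P_J\chi\|\leq\min\big(a/6,\ \Phi_b(d(J))\big)+\tfrac76\,a\,\gamma(J).
\end{equation}
In particular $\|P_J\chi\|\leq4a/3$ when $J$ lies in one piece.

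\emph{Step 3: reducing the norm.} Start with $H_{\min I-1}=0$. For $m\in I$ we construct extensions $H_m\colon\wt S\to P_{I\cap[m]}W$ of $P_{I\cap[m]}u$ such that, for all intervals $J$,
\begin{equation}\label{e:ind}
\|H_m\|\leq5a,\qquad\|P_JH_m\|\leq\min\big(10a,\ \Phi_a(d(J\cap I))\big).
\end{equation}
Suppose this has been done up to $m-1$. By \eqref{e:phi}, \eqref{e:ind} and (C2), the operator $H_{m-1}$ is $\Lambda a$-controlled. Its norm on $S$ is at most $a/\Gamma\leq a/3$. Let $e_m$ be obtained from $H_{m-1}$ by Lemma~\ref{l:step}(b) with $k=m$, and set
\[
H_m=(1-\gamma_m)H_{m-1}+\gamma_me_m+\chi_m .
\]
Then $H_m-H_{m-1}$ maps into $F_m$ and agrees with $P_{\{m\}}u$ on $S$. It remains to check \eqref{e:ind}.

Put $\pi_k=\prod_{k<i\leq m}(1-\gamma_i)$. Then
\[
H_m=\sum_{k\in I\cap[m]}\pi_k\gamma_ke_k+\sum_{k\in I\cap[m]}\pi_k\chi_k .
\]
Since $\pi_k\gamma_k=\pi_k-\pi_{k-1}$, the first sum has norm at most $a$. Split the second sum according to the pieces. The $\pi_k$ are nondecreasing, so by summation by parts the portion over an interval $[s,t]$ inside one piece has norm at most $\pi_t\cdot4a/3$. Number the pieces backwards as $0,1,2,\dots$, beginning with the one that contains $m$. The product of the $1-\gamma_k$ over a full window is at most $\exp(-1)$. So $\pi_t\leq\exp(1-i)$ on piece $i\geq1$, and
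\[
\|H_m\|\leq a+\frac{4a}3\Big(1+\sum_{i\geq1}\exp(1-i)\Big)\leq5a .
\]

For the other estimate we may assume that $J=(l,k]\subset I\cap[m]$. Then $P_JH_m=H_k-H_l$ has norm at most $10a$. By \eqref{e:rec} this suffices if $d(J)>r$. If $d(J)\leq r$, write
\[
H_k-H_l=P_J\chi+\sum_{i\in J}\gamma_i(e_i-H_{i-1}).
\]
Since $\|e_i-H_{i-1}\|\leq6a$, it follows from \eqref{e:chi}, \eqref{e:gam} and \eqref{e:rec} that
\[
\|H_k-H_l\|\leq\Phi_b(d(J))+8a\gamma(J)\leq\Phi_b(d(J))+16a\,d(J)/r=\Phi_a(d(J)).
\]
This proves \eqref{e:ind}. Taking $\theta_I=H_{\max I}$ gives $(*)_a$.
\end{proof}

Let $X_Z\subset W^*$ be the closed span of the ranges of the projections $P_{\{k\}}^*$. By Lemma~\ref{l:bc}, these ranges form a shrinking FDD of $X_Z$, and the natural map $W\to X_Z^*$ is a surjective isomorphism.

\begin{proposition}\label{p:cot}
Every subspace of $X_Z$ has cotype $2$ and the Gordon--Lewis property. Restriction to $V$ defines an operator $Q$ from $X_Z$ onto $Z$. Its kernel is infinite-dimensional and has a shrinking basis and Schur dual.
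\end{proposition}

\begin{proof}
Let $w_1,\dots,w_n\in\bigcup W_k$ satisfy $\sum\|w_i\|^2\leq1$, and let $u\colon\ell_2^n\to W$ send the unit vectors to the $w_i$. Since $\|P_Ju\|^2\leq\sum\|P_Jw_i\|^2$, Lemma~\ref{l:bc} and (C2) show that $u$ is $2\Lambda$-controlled.

By Khintchine's inequality and Proposition~\ref{p:ext}, the map $r_i\mapsto w_i$ therefore extends to an operator $L_1(\{-1,1\}^n)\to W$ of norm at most an absolute constant $C$. That is, there is $\psi\colon\{-1,1\}^n\to C\,B(W)$ with $\E(r_i\psi)=w_i$. For $x_1,\dots,x_n\in X_Z$,
\[
\sum x_i(w_i)=\E\Big\langle\sum r_ix_i,\psi\Big\rangle\leq C\,\E\Big\|\sum r_ix_i\Big\| .
\]
The supremum of the left side over all choices of the $w_i$ is $(\sum\|x_i\|^2)^{1/2}$. This proves cotype~2.

Next let $T$ be an operator on a subspace of $X_Z$ with $2$-summing norm less than one, and let $G$ be a finite-dimensional subspace of its domain. Pietsch's theorem gives $w_i$ as above with $\|Tx\|^2\leq\sum x(w_i)^2$ for $x\in G$. So $T|_G$ is the map $x\mapsto x\circ u\in\ell_2^n$ followed by a contraction. Embed $\ell_2^n$ isometrically into $\ell_\infty$, and extend $u$ to $\theta\colon\ell_\infty\to W$ by Proposition~\ref{p:ext}. Then $x\mapsto x\circ\theta$ factors $T|_G$ through the $L_1$-space $\ell_\infty^*$, with a bound independent of $G$. Such factorizations are locally determined (cf.~\cite[Chapter~9]{DJT}), and $1$-summing operators are $2$-summing. The Gordon--Lewis property follows.

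Restriction to $V$ sends the range of $P_{\{k\}}^*$ into the span of the $k$th basis vector of $Z\subset V^*$. So $Q$ maps into $Z$. Its adjoint is the inclusion of $V$ into $W$. Hence $Q$ is onto and $(\ker Q)^*$ is isomorphic to $W/V$, so Lemma~\ref{l:schur} applies.

Finally, $\ker Q$ is invariant under the $P_J^*$ and so inherits a shrinking FDD. The $k$th block consists of the functionals that depend only on the $\ell_\infty^{N_k}$-component. By Lemma~\ref{l:bc} and the proof of Lemma~\ref{l:step}(a), it is $2\Lambda\Gamma$-isomorphic to $\ell_1^{N_k}$. The unit vector bases of the blocks, taken in order, form a shrinking basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quo}]
By Zippin's theorem~\cite{Z}, $E$ embeds into a space $Z$ with a shrinking basis. After renorming, the basis is normalized and bimonotone. Take $X=Q^{-1}(E)\subset X_Z$ in Proposition~\ref{p:cot}.
\end{proof}

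For Theorem~\ref{t:ex} we need a result of Casazza and Odell~\cite{CO} (cf.~\cite[Chapter~V]{CS}).

\begin{fact}\label{f:ts}
Tsirelson's space is reflexive and has a normalized $1$-unconditional basis $\{t_i\}$ with the following property. There is $c>0$ such that, for every $k$, any $k$ disjointly supported vectors $z_1,\dots,z_k$ in the closed span of $\{t_i\}_{i\geq k}$ satisfy $\|\sum z_i\|\geq c\sum\|z_i\|$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{t:ex}]
Choose $k_1<k_2<\cdots$ so that $5^n\leq k_m$ whenever $h(n)\leq m$. Let $Z$ be the closed span of $\{t_{k_m}\}$, and let $X=\ker Q\subset X_Z$. By Proposition~\ref{p:cot}, only (c) remains.

Let $D\leq k_m$ and $f_1,\dots,f_D\in B(V)$. From the $m$th coordinate on, the coordinatewise maximum $\max_i|f_i|$ is a sum of $D$ disjointly supported vectors of $B(V)$. By Fact~\ref{f:ts} and duality,
\begin{equation}\label{e:max}
\big\|\max_i|f_i|\big\|\leq m+1/c .
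\end{equation}

Let $G\subset X$ have dimension $n$, and put $m=\lceil h(n)\rceil$ and $D=5^n$. Using a $\frac12$-net in the unit sphere of $G$, find $w_1,\dots,w_D\in\bigcup B(W_k)$ with $\max_i|x(w_i)|\geq\|x\|/3$ for $x\in G$. By Lemma~\ref{l:bc}, $w_i$ has a control of mass at most $4\Lambda^2$. This control can be written as $\E\|P_Jf_i\|$, where $f_i$ is a random finitely supported vector that takes finitely many values and has norm at most $4\Lambda^2$. Take the $f_i$ independent. Then
\[
d(J)=\E\big\|P_J\max_i|f_i|\big\|
\]
is a control for every $w_i$. By \eqref{e:max} its mass is at most $4\Lambda^2(m+1/c)$.

So the operator $\ell_1^D\to W$ that sends the unit vectors to the $w_i$ is $2\Lambda(m+1/c)^{1/2}$-controlled. Embed $\ell_1^D$ isometrically into $\ell_\infty^{2^D}$, and let $\theta$ be the extension from Proposition~\ref{p:ext}. For $x\in G$, the vector $x\circ\theta\in\ell_1^{2^D}$ satisfies
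\[
\|x\|/3\leq\|x\circ\theta\|_1\leq20\Gamma\Lambda(m+1/c)^{1/2}\|x\| .
\]
Since $m\leq2h(n)$, this proves (c).
\end{proof}

\section{A SPACE THAT EMBEDS INTO NO SPACE WITH SCHUR DUAL}\label{S:no}

The space in Theorem~\ref{t:no} comes from a family $\F$ of clopen subsets of a Cantor set. Its members overlap so little that their indicators are images of a bounded set in a space of nontrivial type (Proposition~\ref{p:type}). Yet $\F$ is so rich that this is impossible for a space with Schur dual (Proposition~\ref{p:wc}).

Fix positive integers $N(0),N(1),\dots$ in which each positive integer occurs infinitely often. Define the levels of a tree by letting $K_0$ be one point and
\[
K_{m+1}=K_m^{N(m)}\times[2^m]\times[N(m)].
\]
The parent of $(a,n,i)$ is the $i$th entry $a_i$ of $a$. All nodes of a given level have the same number of children. Let $K$ be the compact space of branches and $\lambda$ its uniform probability measure. The \emph{cylinder} of a node is the set of branches through it.

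The sets $\{a\}\times\{n\}\times[N(m)]$ are the \emph{blocks} of level $m+1$. Let $A(a,n)$ be the union of the cylinders of the nodes in this block. Two branches \emph{clash} at a level if their nodes at that level are distinct and lie in the same block. A finite tuple of branches is \emph{free} if no two of its entries clash at any level. Free tuples of nodes of level $m$ are defined in the same way, using levels up to $m$. Let $\F$ consist of the sets $A(a,n)$ with $a$ free, regarded as indexed by their blocks. The definitions give the following.
\begin{enumerate}
\item[(T1)] Distinct members of $\F$ of the same level are disjoint. If $A,A'\in\F$ and $A'$ has the higher level, then $A'$ meets at most one of the cylinders that make up $A$.
\item[(T2)] A uniformly chosen child of a node of level $m$ lies in a given block with probability at most $2^{-m}$.
\end{enumerate}

We use the following two known results.

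\begin{fact}[\cite{PX}]\label{f:px}
Let $bv$ be the space of scalar sequences of bounded variation. For $2<p<\infty$, the real interpolation space $(bv,\ell_\infty)_{1-1/p,\,p}$ has type $2$.
\end{fact}

\begin{fact}[\cite{K}, cf.~\cite{KP}]\label{f:kp}
Let $R$ be a Banach space of nontrivial type that is a linear subspace of a vector space $M$. Let $\Omega\colon c_{00}\to M$ be homogeneous, and suppose that $\Omega(x+y)-\Omega x-\Omega y$ always lies in $R$ and has norm at most $C(\|x\|_2+\|y\|_2)$. Then $\|g-\Omega x\|_R+\|x\|_2$ is equivalent to a norm on $\{(g,x)\in M\times c_{00}\colon g-\Omega x\in R\}$. The completion contains $R$, with quotient isomorphic to $\ell_2$.
\end{fact}

\begin{proposition}\label{p:type}
There are a separable space $X$ of type $p$ for all $p<2$, an operator $T\colon X\to C(K)$, and a bounded family $\{x_A\}_{A\in\F}$ in $X$ with $Tx_A=1_A$.
\end{proposition}

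\begin{proof}
Order $K$ lexicographically, so that cylinders are intervals. Let $R$ be the closure of the locally constant functions in $(BV(K),\ell_\infty(K))_{7/8,\,8}$. It is separable and injects continuously into $C(K)$. The functions that are constant on the cylinders of a given level span a space isomorphic, uniformly in the level, to a subspace of $(bv,\ell_\infty)_{7/8,\,8}$. So $R$ has type~2 by Fact~\ref{f:px}.

Let $\Sigma(n)$ be the set of linear combinations of at most $n$ indicators of cylinders. A function $g\in\Sigma(n)$ has variation at most $4n\|g\|_\infty$. By the interpolation inequality,
\begin{equation}\label{e:int}
\|g\|_R\leq Cn^{1/8}\|g\|_\infty\qquad(g\in\Sigma(n)).
\end{equation}

For $x\in c_{00}(\F)$ put $f_x=\sum x(A)1_A$. From each $A\in\supp x$ remove those of its cylinders that meet a member of $\supp x$ of higher level, and call the rest $A^\circ$. Put $\omega(x)=\sum x(A)1_{A^\circ}$. By (T1) the sets $A^\circ$ are disjoint, and at most $|\supp x|^2$ cylinders were removed. Thus
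\begin{equation}\label{e:om}
\|\omega(x)\|_\infty\leq\|x\|_\infty,\qquad f_x-\omega(x)\in\Sigma(|\supp x|^2).
\end{equation}
If $\|x\|_2=1$, let $x^j$ be the restriction of $x$ to $\{A\colon2^{-j-1}<|x(A)|\leq2^{-j}\}$, and put $\Omega x=\sum_{j\geq0}\omega(x^j)$. This map is odd, so it extends to a homogeneous map $\Omega\colon c_{00}(\F)\to C(K)$. We have $\|\Omega x\|_\infty\leq2\|x\|_2$, and $\Omega e_A=1_A$ for the unit vectors $e_A$.

Fix $n\geq0$. By keeping the terms with $j<n$, we obtain for each $x$ with $\|x\|_2\leq1$ a vector $x'$ such that
\[
\|x-x'\|_\infty\leq2^{-n},\quad|\supp x'|\leq4^n,\quad\operatorname{dist}_\infty\big(\Omega x-f_{x'},\Sigma(16^n)\big)\leq2\cdot2^{-n}.
\]
Now let $\|x\|_2+\|y\|_2\leq1$ and $\Delta=\Omega(x+y)-\Omega x-\Omega y$. The vector $z=(x+y)'-x'-y'$ satisfies $\|z\|_\infty\leq3\cdot2^{-n}$ and $|\supp z|\leq3\cdot4^n$. Applying \eqref{e:om} to $z$, we find $g_n\in\Sigma(12\cdot16^n)$ with $\|\Delta-g_n\|_\infty\leq9\cdot2^{-n}$. We may take $g_0=0$. By \eqref{e:int}, $\|g_{n+1}-g_n\|_R\leq C'2^{-n/2}$. Hence $\Delta\in R$, with norm bounded by an absolute constant.

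Let $X$ be the space given by Fact~\ref{f:kp}. It has type $p$ for all $p<2$ by Fact~\ref{f:3sp}. The map $T(g,x)=g$ is bounded, since $\|g\|_\infty\leq\|g-\Omega x\|_\infty+2\|x\|_2$. Take $x_A=(1_A,e_A)$.
\end{proof}

For $A\in\F$, let $\lambda_A$ be the normalized restriction of $\lambda$ to $A$. We also view it as a functional on $L_\infty(\lambda)$.

\begin{proposition}\label{p:wc}
Suppose that $Y$ does not contain $\ell_1$, and let $T\colon Y\to L_\infty(\lambda)$ be an operator. Then there are disjoint sets $A_l\in\F$ such that $\{T^*\lambda_{A_l}\}$ is weakly Cauchy in $Y^*$.
\end{proposition}

\begin{proof}
We find smaller and smaller sets of free tuples on which $T(B(Y))$ is close to a finite set. The $A_l$ are then chosen so that a sample, with one point from each of many $A_l$, is likely to be such a tuple.

Assume that $\|T\|\leq1$. Let $G$ be the set of Borel functions $K\to[-1,1]$ that represent elements of $T(B(Y))$. For a tuple $P=(p_1,\dots,p_N)$ put $P(f)=N^{-1}\sum f(p_i)$. The set of all finite tuples carries the measure that equals $\lambda^N$ on each $K^N$. For a clopen set $O\subset K$ and a finite set $\HH$ of bounded Borel functions, let
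\[
\U(O,\HH)=\{P\colon P\text{ is free, has entries in }O,\text{ and }P(f)>0\text{ for all }f\in\HH\}.
\]
Start with $O_0=K$ and $\HH_0=\emptyset$. Suppose that $\U(O_{j-1},\HH_{j-1})$ has positive measure. This holds for $j=1$, because tuples of length one are free.

\emph{Step 1: a finite approximation.} We claim that there is a nonempty finite set $G_j\subset G$ with the following two properties. First, if
\[
\HH_j'=\HH_{j-1}\cup\{|g-g'|-1/j\colon\ g,g'\in G_j,\ g\neq g'\},
\]
then $\U_j=\U(O_{j-1},\HH_j')$ has positive measure. Second, for each $g\in G$,
\begin{equation}\label{e:net}
\min_{g'\in G_j}P(|g-g'|)\leq1/j\qquad\text{for almost every }P\in\U_j.
\end{equation}
Begin with a single function. Whenever \eqref{e:net} fails for some $g$, add that $g$; this preserves the first property. Suppose that the process produces an infinite sequence $g_1,g_2,\dots$. For each $n$, averaging over a suitable set of tuples of positive measure gives a positive norm one functional $\varphi_n$ on $L_\infty(\lambda)$ with $\varphi_n(|g_i-g_k|)\geq1/j$ for $i<k\leq n$. A weak$^*$ cluster point $\varphi$ satisfies this for all $i<k$. Represent $L_\infty(\lambda)$ as a space of continuous functions and $\varphi$ as a measure. Dominated convergence shows that $\{g_i\}$ has no weakly Cauchy subsequence. This contradicts Rosenthal's $\ell_1$ theorem, and the claim follows.

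\emph{Step 2: the set $A_j$.} Choose $N$, $\eta_j>0$ and a set $\U\subset\U_j\cap K^N$ of positive measure such that $P(f)>2\eta_j$ for all $P\in\U$ and $f\in\HH_j'$. Put $\HH_j=\{f-\eta_j\colon f\in\HH_j'\}$.

Consider a level $m$ with $N(m)=N$. Choose $P\in K^N$ and $n\in[2^m]$ uniformly and independently. Let $a$ be the tuple of level $m$ nodes of $P$, and let $A=A(a,n)$. If $i\in[N]$ is also chosen uniformly, then $(a,n,i)$ is uniform on $K_{m+1}$. Write $f_m$ for the conditional expectation of a bounded Borel function $f$ on level $m$. Then
\[
\E|\lambda_A(f)-P(f)|\leq\|f_{m+1}-f_m\|_1+\|f_m-f\|_1 ,
\]
which tends to zero as $m\to\infty$. The probability that some entry of $P$ lies in $A$ is at most $N2^{-m}$. So for large $m$ the following event has positive probability:
\[
P\in\U,\qquad P\text{ has no entry in }A,\qquad\lambda_A(f)>0\text{ for all }f\in\HH_j .
\]
Fix such an $m=m_j$, with $m_j>m_{j-1}$ if $j>1$. Then fix a value of $(a,n)$ on which the event still has positive probability. This $a$ is free, so $A_j=A(a,n)$ belongs to $\F$. Let $O_j$ be the union of the cylinders of the entries of $a$, with $A_j$ removed. Then $\U(O_j,\HH_j)$ has positive measure, and the induction continues.

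Since $O_{j-1}$ is a union of cylinders of level $m_j$, we have $A_j\cup O_j\subset O_{j-1}$. Hence the $A_j$ are disjoint, and
\begin{equation}\label{e:mar}
A_l\subset O_{j-1}\quad\text{and}\quad\lambda_{A_l}(f)>\eta_j\qquad(l\geq j,\ f\in\HH_j').
\end{equation}

\emph{Step 3: samples rarely clash.} Let $q_l$ be independent random branches with laws $\lambda_{A_l}$, and let $l<l'$. Both $q_l$ and $q_{l'}$ pass through entries of the free tuple that defines $A_l$. So they do not clash at levels up to $m_l$. They do not clash at level $m_l+1$, since $q_l\in A_l$ and $q_{l'}\notin A_l$. Beyond that level $q_l$ moves to uniformly chosen children. By (T2),
\begin{equation}\label{e:cl}
\mathbb P(q_l\text{ and }q_{l'}\text{ clash})\leq\sum_{m>m_l}2^{-m}=2^{-m_l}.
\end{equation}

\emph{Step 4: conclusion.} Choose an infinite set $M\subset\N$ along which $\lambda_{A_l}(g')$ converges for every $g'\in\bigcup G_j$. We show that $y_l^*=T^*\lambda_{A_l}$ is weakly Cauchy along $M$. If not, there are $y^{**}\in B(Y^{**})$, $\alpha\in\mathbb R$ and $\varepsilon>0$ such that each of the inequalities
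\[
y^{**}(y_l^*)>\alpha+\varepsilon,\qquad y^{**}(y_l^*)<\alpha-\varepsilon
\]
holds for infinitely many $l\in M$. Fix $j>3/\varepsilon$.

Let $I\subset M\cap[j,\infty)$ consist of $L$ indices of the first kind and $L$ of the second. Put $s_l=1$ on the former and $s_l=-1$ on the latter. By Goldstine's theorem there is $g\in G$ with
\begin{equation}\label{e:big}
\frac1{2L}\sum_{l\in I}s_l\lambda_{A_l}(g)>\varepsilon .
\end{equation}
Let $P=(q_l)_{l\in I}$. By Chebyshev's inequality we can fix $L$, depending on $j$ but not on $I$ or $g$, such that with probability at least $2/3$,
\[
\Big|P(f)-\frac1{2L}\sum_{l\in I}\lambda_{A_l}(f)\Big|<\min(\eta_j,1/j)
\]
for all $f\in\HH_j'\cup\{|g-g'|\colon g'\in G_j\}$. Now take $\min I$ large. By \eqref{e:cl}, $P$ is then free with probability at least $2/3$. By the choice of $M$, we also have
\begin{equation}\label{e:small}
\Big|\frac1{2L}\sum_{l\in I}s_l\lambda_{A_l}(g')\Big|\leq\frac1j\qquad(g'\in G_j).
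\end{equation}
When both events occur, $P\in\U_j$ by \eqref{e:mar}. The law of $P$ is absolutely continuous with respect to $\lambda^{2L}$, so \eqref{e:net} holds at one such outcome. Thus some $g'\in G_j$ satisfies
\[
\frac1{2L}\sum_{l\in I}\lambda_{A_l}(|g-g'|)\leq\frac2j .
\]
With \eqref{e:big} and \eqref{e:small} this gives $\varepsilon<3/j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:no}]
Take $X$, $T$ and $\{x_A\}$ from Proposition~\ref{p:type}. Suppose that $X$ embeds into a space $Y$ with Schur dual. Then $Y$ does not contain $\ell_1$. Since $L_\infty(\lambda)$ is injective, $T$ extends to an operator $\wt T\colon Y\to L_\infty(\lambda)$. Proposition~\ref{p:wc} gives disjoint sets $A_l\in\F$ such that $y_l^*=\wt T^*\lambda_{A_l}$ is weakly Cauchy, and hence norm convergent. This is impossible, because $y_l^*(x_{A_k})=\delta_{lk}$ and $\{x_{A_k}\}$ is bounded.
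\end{proof}

\end{document}
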